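\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cG}{\mathcal G}
\newcommand{\mC}{\mathsf C}
\newcommand{\mG}{\mathsf G}

\title{The local limit of random $K_t$-minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{graph minors, local convergence, subcritical classes, asymptotic enumeration}

\begin{document}

\begin{abstract}
For every sufficiently large $t$ we prove that the uniform random labelled
$K_t$-minor-free graph has a quenched local limit, that its giant component
rescaled by $\sqrt n$ converges to the Brownian tree, and that the number of
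such graphs on $n$ vertices is asymptotic to $g\,n^{-5/2}\gamma^n n!$. In
contrast to planar and cubic planar graphs there is no giant core: the largest
block has $O(\log n)$ vertices. All of this follows from our main technical
result, that the class is subcritical. Its proof combines graph minor structure
theory with weight comparisons and uses no exact enumeration.
\end{abstract}

\maketitle

\section{Introduction}

A graph is $K_t$-minor-free if no sequence of deletions and edge contractions
turns it into the complete graph $K_t$. Every proper minor-closed class of
graphs lies inside one of these classes. Random graphs from a minor-closed class
are well understood when the class has an exact decomposition, and two kinds of
behaviour have been found. Forests and series-parallel graphs, the cases $t=3$
and $t=4$, have counting exponent $-5/2$ and look like trees
\cite{BGKN,DFKKR,PSW}. Planar graphs have exponent $-7/2$ and a giant
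$3$-connected component \cite{GN,GNR}. Stufler obtained the local limits of
cubic planar graphs \cite{S1} and of planar graphs \cite{S2} by decorating the
limit of such a core with independent Boltzmann networks.

For $t\ge6$ no exact decomposition is available. The number of $K_t$-minor-free
graphs on $n$ labelled vertices is known to be $(\gamma+o(1))^nn!$
\cite{NSTW,MSW}, and McDiarmid \cite{McD} described their small components. To
our knowledge, neither the polynomial correction nor a limit object was known
for any such $t$. Local convergence under excluded minors was raised by
Georgakopoulos and Wagner \cite{GW1}.

Let $\mC_n$ be uniform among the connected $K_t$-minor-free graphs on
$\{1,\dots,n\}$, and let $v_n$ be a uniform vertex of it. Our first result gives
its local shape.

\begin{theorem}\label{te:main}
There is an absolute constant $t_0$ with the following property. For every
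$t\ge t_0$ there is a random infinite, locally finite rooted graph $\hat\mC$
such that
\[
\mathfrak L\big((\mC_n,v_n)\mid \mC_n\big)\ \xrightarrow{\ p\ }\ \mathfrak L(\hat\mC)
\]
in the local topology.
\end{theorem}

In other words, the proportion of vertices with any given $k$-neighbourhood
converges in probability to a constant. The limit is a one-way infinite chain of
finite blocks with finite graphs attached, and we construct it in
Section~\ref{sec:limits}. The second result concerns the global shape.

\begin{theorem}\label{te:main2}
For every $t\ge t_0$ there are constants $g,\gamma,\kappa>0$ such that:
\begin{enumerate}
\item the number of $K_t$-minor-free graphs on $\{1,\dots,n\}$ is
$(1+o(1))\,g\,n^{-5/2}\gamma^nn!$;
\item with high probability the largest block of $\mC_n$ has $O(\log n)$
vertices;
\item $\mC_n$, with distances multiplied by $\kappa n^{-1/2}$, converges in
distribution to the Brownian continuum random tree in the Gromov--Hausdorff
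sense.
\end{enumerate}
\end{theorem}

Both theorems follow by established methods from one inequality, whose proof
takes up almost all of the paper. Let $B(x)=\sum_n u_nx^n$ be the exponential
generating series of the $K_t$-minor-free blocks, and let $\rho$ be its radius
of convergence. We have $0<\rho<\infty$ by \cite{NSTW}.

\begin{theorem}\label{te:main3}
For $t\ge t_0$ the class of $K_t$-minor-free graphs is subcritical, that is,
$\rho B''(\rho)>1$.
\end{theorem}

Subcritical classes that contain all planar graphs were first constructed in
\cite{GW2}, by prescribing the blocks. Here the blocks are not known explicitly.
Our value of $t_0$ is very large, and we prove nothing for $6\le t<t_0$. Nor do
we obtain formulas for the constants.

\subsection*{Summary of proof strategy}
We assume $\rho B''(\rho)\le1$ and show that $B$ converges beyond $\rho$, which
is absurd.

\paragraph{First part.}
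A block with a small separator between two large sides is glued from smaller
blocks. Section~\ref{sec:red} exploits this through a bootstrap, in the spirit
of the tree graph inequalities of percolation \cite{AN}. It reduces the problem
to showing that blocks without such separators are exponentially rare.

\paragraph{Second part.}
Section~\ref{sec:str} draws these blocks on a surface, with vortices and with at
most $t-5$ apex vertices attached to the bulk of the drawing. It also shows that
the drawing may be changed far from the vortices without creating a $K_t$ minor.
The tools come from the theory of Robertson and Seymour.

\paragraph{Third part.}
A vertex of the bulk, with all its decorations, has weight $O(1/t)$. This
follows by comparison with graphs of tree-width $t-2$, which have about $t$
times more choices per vertex, as in \cite{BNS}. It is not enough, because a few
bulk vertices of large degree could span a long vortex. In
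Section~\ref{sec:count} we compare such a configuration with those in which the
vortex is spanned by chords instead. There are exponentially more of the latter,
and they can be decoded without knowing the drawing.

\subsection*{Notation}
We write $\cG$ for the class of $K_t$-minor-free graphs. It is closed under
clique-sums. A \emph{block} is a $2$-connected graph or $K_2$. A labelled object
with $n$ vertices has \emph{weight} $x^n/n!$, and the weight of a family is the
sum of the weights of its members. The set of outside neighbours of a vertex set
$U$ is $N(U)$, and $N[U]=U\cup N(U)$. \emph{Bounded} means bounded in terms of
$t$. Constants $c,C$ and those in $O(\cdot)$ may depend on $t$ unless they are
called absolute. In Sections \ref{sec:red}--\ref{sec:count} we assume
\begin{equation}\label{eq:ass}
\rho B''(\rho)\le1 .
\end{equation}

\section{Reduction to unbreakable graphs}\label{sec:red}

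\subsection{Pinned graphs and flaps}

A graph with a list of marked vertices is \emph{pinned} if, after the deletion
of at most one vertex, every component contains a marked vertex.

\begin{lemma}\label{le:pin}
For $x<\rho$, the pinned graphs of $\cG$ with at most a given number of marks
have finite weight.
\end{lemma}

\begin{proof}
Each leaf of the block forest accounts for a mark. So the graph is assembled
from a limited number of blocks, with a limited number of distinguished
vertices, and a limited number of chains of blocks. All derivatives of $B$ are
finite at $x$. Chains have finite weight because $xB''(x)<1$.
\end{proof}

For a connected vertex set $U$ of a graph, let $U^+$ be the graph induced on
$N[U]$ with $N(U)$ turned into a clique. We call $U$ \emph{compatible} if
$U^+\in\cG$. We call it a \emph{flap} on $N(U)$ if moreover $|N(U)|\ge2$ and
$U^+$ is $2$-connected. Let $w_j$ be the weight of the flaps on a fixed set of
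$j$ vertices, where only the vertices of $U$ are counted. For $0\le a\le t-5$
put
\[
V_a=2^a e^{\sum_j\binom a{j-1}w_j},\qquad
D_a=2e^{\sum_j\binom a{j-2}w_j},\qquad
E_a=e^{\sum_j\binom a{j-3}w_j}.
\]
These are the weights of all ways to decorate a vertex, a pair and a triple with
edges and flaps, when $a$ further vertices are available as attachments.

\begin{lemma}\label{le:eps}
For $x<\rho$ we have $xV_aD_a^3E_a^2\le 4/(t-2)$.
\end{lemma}

\begin{proof}
Let $k=t-2$ and start with a set $S_0$ of $k$ vertices. In step $i=1,\dots,n$
choose $s_i\in S_{i-1}$, add a vertex $y_i$, and put $S_i=S_{i-1}-s_i+y_i$. Join
$y_i$ to any subset of $S_{i-1}$ that contains $s_i$, and that contains
$s_{i+1}$ if $i<n$ and $s_{i+1}\ne y_i$. Attach any set of flaps to each subset
of $S_{i-1}+y_i$ that contains $y_i$. The result is a subgraph of a clique-sum
of copies of $K_{t-1}$ and of graphs $U^+$, so it lies in $\cG$. It is pinned
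when $S_0$ and $S_n$ are marked.

The marked graph determines its construction. The edges $s_iy_i$ form $k$
disjoint paths from $S_0$ to $S_n$, so a $k$-set $Y$ that separates $S_0$ from
$S_n$ has one vertex on each path. Say that step $i$ is done if $y_i$ does not
come after $Y$ on its path. If step $i+1$ is done, then $s_{i+1}$ comes strictly
before $Y$. As $y_i$ is equal or adjacent to $s_{i+1}$, step $i$ is done too.
Hence $S_0,\dots,S_n$ are the only such separators. They determine the $s_i$ and
$y_i$, and the flaps are the remaining components.

Summing over $n$, Lemma~\ref{le:pin} gives
$kx2^{k-2}\exp\sum_j\binom k{j-1}w_j<1$. It remains to note that $a+3\le k$ and
$\binom a{j-1}+3\binom a{j-2}+2\binom a{j-3}\le\binom{a+3}{j-1}$.
\end{proof}

\subsection{The bootstrap}

A vertex set is \emph{$(M,K)$-unbreakable} if every separation of order at most
$K$ has a side that contains at most $M$ of its vertices. A graph is
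$(M,K)$-unbreakable if its whole vertex set is. Sections \ref{sec:str} and
\ref{sec:count} prove the following.

\begin{proposition}\label{pro:key}
For $t\ge t_0$ there are $K$ and $c>0$ such that, for every $M\ge K$, the
$(M,K)$-unbreakable blocks of $\cG$ have finite weight at $x=\rho(1+c/M)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{te:main3}, given Proposition~\ref{pro:key}]
Let $x\in[\rho,2\rho]$, and let $G\in\cG$ be a block with $n$ vertices, $n$
large. For $|X|\le K$, call a component of $G-X$ \emph{full} if its
neighbourhood is $X$. A \emph{piece} is a union of components of $G-X$ that
includes a full one and omits a full one. Contracting the omitted one and
deleting the other omitted components gives a block of $\cG$ with one
distinguished vertex. So the pieces with $j$ vertices have weight at most
\begin{equation}\label{eq:piece}
C\sum_{j<i\le j+K+1} i\,u_ix^i .
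\end{equation}

\emph{Balanced blocks.} Call $G$ balanced if deleting some set of at most $K$
vertices leaves only components of size at most $0.9n$. Then $G-X$ is the union
of two pieces of size at least $cn$, for some $X$ with $|X|\le K$. To see this,
group the components by their neighbourhoods and take the largest group. If its
components are all smaller than $2^{-K-3}n$, divide it into two nearly equal
parts. Otherwise it has a large component $U$. Group the components of $G-N[U]$
in the same way, and take the largest group as one piece. The component
containing $U$ is full for the neighbourhood of this group.

\emph{Unbalanced blocks.} Every graph has a tree-decomposition of adhesion at
most $K$ whose bags are $(K,K)$-unbreakable \cite{CKL}. A central bag is thus a
$(K,K)$-unbreakable set $\beta$ such that each component of $G-\beta$ has at
most $n/2$ vertices and at most $K$ neighbours. Take $\beta$ minimal with these
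properties. Let $X$ be the neighbourhood of a component of $G-\beta$, and let
$U$ be the component of $G-X$ with more than $0.9n$ vertices. The set
$\beta\cap N[U]$ has the same properties, so it equals $\beta$. Hence $U$ is
full. Therefore the \emph{group} of all components of $G-\beta$ with
neighbourhood $X$ is a piece with at most $n/10$ vertices, and it comprises all
full components of $G-X$ other than $U$.

We now replace large groups by small ones, as in \cite{BFL}. Two groups on the
same set $X$ are equivalent if the following two conditions hold.
\begin{itemize}
\item Exchanging them in a graph never affects the presence of a $K_t$ minor.
\item For all disjoint $X_1,X_2\subset X$, they need the same number of vertices
to block all $X_1$--$X_2$ paths through the group. Numbers above $K$ are
identified.
\end{itemize}
There are finitely many classes, since excluding a minor is a finite-index
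property. Fix a representative of each, and let $M\ge K$ exceed their sizes. Let
$G'\in\cG$ arise from $G$ by replacing each group with at least $M$ vertices by
its representative.

A separation of $G'$ of order at most $K$ gives a separation of $G$ of no larger
order with the same trace on $\beta$. Hence $G'$ is a block, and one side of the
separation has at most $K$ vertices of $\beta$. This side meets at most $2^K$
groups whose neighbourhood it contains, and at most $K$ others, which meet the
separator. So $G'$ is $(M_1,K)$-unbreakable with $M_1=(2^K+2K)M$. The vertices
of a representative have bounded degree, and $G'-X$ has boundedly many full
components. So a representative is located in $G'$ by one of its vertices and
boundedly many further choices.

\emph{Induction.} Put $T_N=\sum_{M\le n\le N}n^2u_nx^n$. Fix a small $\eta>0$.
By \eqref{eq:ass} we can take $M$ so large that $T_\infty\le\eta/4$ at $x=\rho$.
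Let $x\le\rho(1+\eta/M)$, let $N_0$ be large, and suppose that $N>N_0$ and
$T_{N-1}\le\eta$. We bound the contribution to $T_N$ of the blocks with more
than $N_0$ vertices.

By \eqref{eq:piece}, the balanced ones contribute at most $C\eta^2\le\eta/3$.

For the unbalanced ones, the replaced groups have total weight at most
$C\eta/M$, and at most $C\eta$ if one of their vertices is distinguished. Their
sizes $n_i$ are at most $n/10$, so
$n^3\le C(|G'|^3+\sum n_in_jn_k)$, with the sum over distinct indices. The sum
of $n^3x^n/n!$ over these blocks is therefore at most
\[
C\sum_{G'}|G'|^3\,\frac{\big(x(1+C\eta/M)\big)^{|G'|}}{|G'|!}.
\]
For $\eta$ small, Proposition~\ref{pro:key} bounds this by a constant $C(M)$.
Their contribution to $T_N$ is at most $C(M)/N_0\le\eta/3$.

Finally choose $x>\rho$ so close to $\rho$ that $T_{N_0}\le\eta/3$. Then
$T_N\le\eta$ for all $N$, so $B(x)<\infty$. This contradiction refutes
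\eqref{eq:ass}.
\end{proof}

\section{The structure of unbreakable graphs}\label{sec:str}

From now on $G\in\cG$ is an $(M,K)$-unbreakable block with $n$ vertices, where
$n$ is large in terms of $M$. Deleting at most $K$ vertices therefore leaves a
component with all but at most $M$ vertices. The constant $K$ is chosen last,
larger than the order of all separations used below. No bound in this section
depends on $M$ unless $M$ is displayed. We also fix a large constant $r=r(t)$,
specified in the proof of Lemma~\ref{le:surgery}.

\subsection{Presentations}

\begin{definition}
A \emph{presentation} of a graph $H$ with parameter $\alpha\ge r$ consists of
the following.
\begin{itemize}
\item Sets $Z_0\subset Z\subset V(H)$ of \emph{apices}, with $|Z_0|\le t-5$ and
$|Z|\le\alpha$. Those outside $Z_0$ are \emph{minor}.
\item A closed surface $\Sigma$ of Euler genus at most $\alpha$, on which some
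vertices of $H-Z$, the \emph{nodes}, are placed.
\item Closed discs in $\Sigma$, called \emph{cells} and \emph{holes}, which meet
only in nodes and have nodes only on their boundaries. A cell has one, two or
three nodes. There are between $1$ and $\alpha$ holes.
\item A subgraph of $H-Z$ for each disc. These are edge-disjoint, cover $H-Z$
together with the nodes, and share only the nodes shared by their discs.
\end{itemize}
We require:
\begin{itemize}
\item[(P1)] A cell is a single edge, or consists of components of $H-Z-\{\text{nodes}\}$,
each adjacent to all nodes of the cell.
\item[(P2)] Any two complementary intervals of nodes of a hole are separated in
its graph by at most $\alpha$ vertices.
\item[(P3)] Every node or cell adjacent to a minor apex has distance at most
$\alpha$ from a hole.
\end{itemize}
\end{definition}

The distance in (P3) is defined as follows. The \emph{faces} are the components
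of $\Sigma$ minus the discs and nodes. Deleting a node retracts the discs
slightly from it. A \emph{curve} is a simple arc or simple closed curve that
avoids the cells once certain nodes are deleted, and that crosses at most one
hole, at most once. Its \emph{length} is the number of these nodes. The
\emph{distance} of a point from a disc $O$ is the least number of nodes outside
$O$ on a curve from $O$ to the point. A curve attaining it is a \emph{geodesic}.

Condition (P1) can always be restored by dividing a cell, and by moving
components adjacent to no node into a hole. We do so without comment.

Let $\Gamma$ be the graph on the nodes formed by the boundaries of the cells. By
(P1), a cell with three nodes contracts onto any two sides of its triangle. So
disjoint paths of $\Gamma$ lift to disjoint paths of $H$, and so does any minor
model that does not need all three sides of one cell.

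Our presentations will have a number of nodes that tends to infinity with $n$.
Call a region \emph{small} if it has at most $M$ nodes. If a closed curve of
bounded length separates $\Sigma$, then its nodes, $Z$ and a set from (P2)
separate $H$. So exactly one side is small, and that side contains at most $M$
vertices. A presentation is \emph{$\lambda$-regular} if:
\begin{itemize}
\item[(R1)] no curve of length at most $\lambda$ joins two holes;
\item[(R2)] every closed curve of length at most $\lambda$ bounds a small disc
that meets at most one hole;
\item[(R3)] no small disc bounded by a curve of length less than $r$ contains
both a hole and a node in its interior.
\end{itemize}

\begin{lemma}\label{le:reg}
Let $\lambda(\cdot)$ be any function. A presentation of an $(M,K)$-unbreakable
graph with bounded parameter can be turned into a $\lambda(\alpha)$-regular one
with bounded parameter $\alpha$. Distances to the nearest hole do not increase,
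and only cells that end up in or next to a hole are changed.
\end{lemma}

\begin{proof}
If (R1) fails, make the nodes of the curve minor apices and merge the two holes
along it.

If (R2) fails, make the nodes of the curve minor apices, together with the set
from (P2) if the curve crosses a hole. Cut $\Sigma$ along the curve, and cap
each new boundary by a hole, merged with the adjacent parts of the crossed hole.
If $\Sigma$ falls apart, put the graph of the small side into a hole of the
other side.

Each of these steps lowers the genus, adding at most two holes, or keeps the
genus and lowers the number of holes. So there are boundedly many of them, and
each raises the parameter by a bounded amount.

If (R3) fails, turn the disc into a hole. This keeps the parameter and lowers
the number of nodes. The new hole is a small side, so altogether only $O(M)$
nodes are lost.
\end{proof}

\subsection{Zones}

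\begin{lemma}\label{le:zone}
Consider a $10s$-regular presentation, with $s\ge r$, and let $O$ be a hole.
There are disjoint cycles $C_1,\dots,C_s$ of $\Gamma$ bounding discs
$O\subset\Delta_1\subset\dots\subset\Delta_s$, the \emph{zones} of $O$, with the
following properties.
\begin{enumerate}
\item[(a)] The nodes of $C_j$ have distance $j$ from $O$, and all nodes and
faces at smaller distance lie inside $C_j$. Zones of different holes are
disjoint.
\item[(b)] A path in $\Delta_j$ that leaves $C_j$ and returns to it meets
$C_{j-1}$. Here $C_0$ is the set of nodes of $O$.
\item[(c)] If $q$ disjoint paths of $\Gamma$ join $C_i$ to $C_j$, then they can
be chosen \emph{orthogonal}: each meets the cycles in order, and each cycle in a
path.
\item[(d)] There are $r$ orthogonal paths from $C_2$ to $C_s$, the \emph{rails}.
\item[(e)] If a closed curve in $\Delta_s$ surrounds $O$ and has $\ell$ nodes,
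all at distance less than $s$, then it encloses $O(M(\ell+1))$ vertices.
\end{enumerate}
Parts (a)--(c) also hold, with $s=5$, for a cell $O$ at distance more than $30$
from all holes. Its zones then contain no hole.
\end{lemma}

\begin{proof}
Call a point \emph{covered} if it lies in a small disc bounded by a closed curve
through $O$ of length at most $4s$. We first find an uncovered point $p$.

If there is a hole other than $O$, then its points are uncovered, by (R2) if $O$
is a hole and by (R3) if $O$ is a cell. Suppose there is none. The loops within
distance $4s$ of $O$ are generated by closed curves made of two geodesics and an
arc, and these are contractible by (R2). So if $\Sigma$ is not a sphere, all
covered points lie in one disc. If $\Sigma$ is a sphere, the fundamental cycle
lemma of Lipton and Tarjan \cite{LT} gives two geodesics which, together with at
most three further nodes, form a closed curve with at most two thirds of the
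nodes on each side. If all points were covered, the part of each geodesic beyond
distance $4s$ would lie in a single small disc. Replacing these parts by the
boundaries of the two discs, we would get a bounded vertex set that breaks the
graph. This is impossible.

Let $B_j$ be the union of $O$, the faces and nodes at distance less than $j$,
and the cells at these nodes. Its interior is connected. Its loops are generated
by curves whose small discs avoid $p$ and the other holes. Adding these discs to
the closure of $B_j$ gives a disc $\Delta_j$ as in (a).

A path as in (b) cuts off from $O$ a face or cell of $B_j$. So it contains a
node at distance less than $j$, and such a node lies in $\Delta_{j-1}$.

For (c) we follow \cite{DKMW}. Choose paths that meet $C_i$ and $C_j$ only at
their ends and have as few edges off the cycles as possible. Suppose a subpath
leaves some $C_h$ outwards and returns to it. Take $h$ minimal and then the
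subpath innermost. It cannot be shortcut along $C_h$, so another path touches
the arc of $C_h$ beneath it from the inside. By (b), that path leaves $C_{h-1}$
outwards and returns, a contradiction. So there is no such subpath, and with (b)
this gives orthogonality.

If (d) failed, Menger's theorem would give a closed curve of length less than
$r$ between $C_2$ and $C_s$ that surrounds $O$. Its inner side is the small one,
because $p$ is uncovered. This contradicts (R3).

For (e), fix a tree of geodesics. Modulo $2$ the curve is a sum of $O(\ell+1)$
closed curves, each made of two geodesics and an arc. Their small discs avoid
$p$, so they cover its inside. It remains to count the vertices in the hole. The
feet of the geodesics divide its nodes into $O(\ell+1)$ intervals, each lying in
one of the small discs. By (P2) choose separations $(A_i,B_i)$ of the graph of
the hole with the first $i$ intervals in $A_i$ and the others in $B_i$. The sets
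$A_{i+1}\cap B_i$ cover this graph. Each is separated by boundedly many vertices
from all nodes outside one small disc, so it has at most $M$ vertices.
\end{proof}

By (a) and (P2), a zone of bounded radius can itself be declared a hole, at the
price of a bounded increase of the parameter.

\subsection{Compatible cells}

A cell with node set $S$, $|S|\ge2$, is \emph{splittable} if it has a vertex
$c\notin S$ such that no component of its graph minus $S+c$ is adjacent to all
of $S$. We may then make $c$ a node and draw these components as cells around
$c$. Splitting preserves compatibility. Indeed, a new component $U'$ misses some
$z\in S$, and the old component $U$ contains a path from $c$ to a neighbour of
$z$ that avoids $U'$. Contracting it into $z$ shows that $U'^+$ is a minor of
$U^+$.

\begin{proposition}\label{pro:pres}
For any function $\lambda(\cdot)$, the graph $G$ has a $\lambda(\alpha)$-regular
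presentation with bounded $\alpha$ in which every cell at distance more than
$\alpha$ from the holes is unsplittable and has only compatible components.
Moreover, no closed curve of length $0$ at such a distance encloses a node in
its small disc.
\end{proposition}

\begin{proof}
\emph{Step 1: the torso.} We use the following theorem of Dvo\v r\'ak and Thomas
\cite{DT}; see also \cite{DEMW}. For every $t\ge5$ there is $\alpha$ such that
every $K_t$-minor-free graph has a tree-decomposition whose torsos have this
form. After deleting a set $Z$ of at most $\alpha$ vertices, the torso is a
graph embedded in a surface of Euler genus at most $\alpha$, together with at
most $\alpha$ vortices of width at most $\alpha$. All but at most $t-5$ vertices
of $Z$ have neighbours only in $Z$ and in the vortices.

Take a bag $\beta$ such that the components of $G-\beta$ have at most $n/2$
vertices. Each is attached to a clique of the torso. The torso has $O(|\beta|)$
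cliques, all of bounded size, and the components attached to one clique have at
most $M$ vertices in total. So $|\beta|\ge cn/M$, and the embedded graph has
many vertices. The torso is unbreakable, since its separations extend to $G$. It
has a presentation with the embedded edges as cells and the vortices as holes;
we add an empty hole if there is none. Regularise it.

\emph{Step 2: the graph $G$.} Declare the zones $\Delta_{\alpha+3}$ to be holes,
and put into them the components of $G-\beta$ whose neighbours lie in $Z$ and
one such zone. Every other component is attached to $Z_0$ and to a clique of
embedded edges. By (R2) and (R3), every embedded triangle outside the new holes
bounds a small disc without a hole. These discs are nested or have disjoint
interiors, and each clique with at least three nodes lies in one of them. Make
the maximal ones cells, and place the remaining components at their edges or
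nodes. Delete the torso edges that are not in $G$. This is a presentation of
$G$.

Next, as long as a small disc that meets no hole is bounded by a curve of length
at most $2$ and has a node in its interior, make it a cell. Regularising and
adding or enlarging holes only changes faces next to holes. So throughout Step 3
we have:
\begin{itemize}
\item[(P4)] the boundary of any such disc passes through a face adjacent to a
hole.
\end{itemize}

\emph{Step 3: incompatible components.} We treat the sets $Y\subset Z_0$ one at
a time, regularising before each. A component of a cell has \emph{type} $Y$ if
its apex neighbours are exactly $Y$. If all incompatible components of type $Y$
lie in the zones $\Delta_{\alpha+40}$, we declare these zones to be holes.
Otherwise let $U$ be one outside them, in a cell $\sigma$ with node set $S$. A
\emph{target} is a cell that has a component of type $Y$ and lies outside
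$\Delta_5(\sigma)$ and outside the zones $\Delta_3$ of the holes. We claim that
there are no $t+9$ targets with disjoint node sets.

Suppose there are. Let $C_j$ denote the cycles around $\sigma$. By (P4) and
Lemma~\ref{le:zone}(c), there are $|S|$ orthogonal paths from $S$ to $C_5$.
Replace each cell by a vertex adjacent to its nodes. In the part of this graph
outside $C_2$, we want $|S|$ disjoint paths from the first nodes of our paths on
$C_2$ to the $t+9$ targets. A separating set of fewer than $|S|$ vertices would
miss one of the orthogonal paths and one of $C_2,C_3,C_4$. So it would separate
that cycle from the targets. It would then yield a closed curve of length at
most $2$ whose small disc has a node of $\sigma$ or of a target in its interior.
By (P4) and (R3), this disc would lie in a zone $\Delta_3$ of a hole, which is
false. So the paths exist.

We thus obtain $|S|$ disjoint connected sets, one for each node of $S$. They are
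pairwise joined by arcs of $C_1$, and each contains a component adjacent to all
of $Y$. Contracting one unused target into each vertex of $Y$ makes $Y$ a
clique. So $U^+$ is a minor of $G$, a contradiction.

Hence boundedly many nodes meet all targets. Put an empty hole next to each of
them, and declare $\Delta_5(\sigma)$ and the zones $\Delta_3$ to be holes. Now
every incompatible component of type $Y$ is in or next to a hole.

\emph{Step 4.} Split cells as long as possible, and regularise once more.
\end{proof}

We fix such a presentation, with $\lambda=10s$ and $s$ large in terms of
$\alpha$ and $t$.

\subsection{Changing the graph far from a hole}

The next lemma is a variant of the irrelevant vertex technique of Robertson and
Seymour. The rerouting is modelled on \cite{GST}. We use the vital linkage
theorem \cite{RS}: if $k$ disjoint paths span a graph, and no other $k$ disjoint
paths have the same pairs of ends, then the tree-width is at most some $f(k)$.

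\begin{lemma}\label{le:surgery}
For each hole there are a bounded $j_*\ge10\alpha$ and a set $Z_*\subset Z_0$
with the following properties.
\begin{enumerate}
\item[(a)] Nodes and cells between $C_{j_*}$ and $C_{8j_*}$ have no apex
neighbours outside $Z_*$.
\item[(b)] Let $G'$ consist of $Z$, the part of $G$ in $\Delta_{j_*}$, and
arbitrary nodes and cells drawn in a disc glued to the outside of $C_{j_*}$.
Assume that these have apex neighbours only in $Z_*$, and that their components
are compatible. Then $G'\in\cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix large bounded numbers $N$ and $j_0\ge10\alpha$, and consider $N^t$
consecutive annuli delimited by the cycles $C_{8^ij_0}$. Divide them into $N$
equal runs. If some run is adjacent to fewer apices than the union of the runs,
pass to that run and repeat. By (P3) this happens at most $t-5$ times. We obtain
$N$ consecutive \emph{belts}, each adjacent to the same set $Z_*\subset Z_0$.
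Let $C_{j_*}$ be the first cycle of the last belt. This gives (a).

Suppose $G'$ has a $K_t$ minor. Then it contains a subdivision $J$ of a graph of
size $O(t^2)$ with a $K_t$ minor. We count the vertices of $Z_*$ in $J$, and
their neighbours in $J$, as branch vertices. One of the first $O(t^2)$ belts
contains no branch vertex. Discard its two boundary cycles, and let $C$ be the
first remaining one. Outside $C$, replace each component of a cell that contains
a branch vertex by a clique on its neighbours, and each other passage of $J$
through a cell by an edge of $\Gamma$. By compatibility the $K_t$ minor
survives. Now $J-Z$ is plane outside $C$, and $J$ has $k=O(t^2)$ subdivided
edges.

Keeping the branch vertices and their incident edges, reroute $J$ within its
union with the cycles of the belt so that it has as few edges off these cycles
as possible. In this union, delete the branch vertices, contract the edges
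common to $J$ and the cycles, and suppress the vertices not on $J$. By
minimality the vital linkage theorem applies. Since $q$ disjoint paths that meet
$q$ disjoint cycles force tree-width at least $q-1$, at most $f(k)+1$ disjoint
subpaths of $J$ meet the first $f(k)+2$ cycles.

Consider the components of the part of $J-Z$ strictly outside $C$. Those that
reach beyond the first $f(k)+3$ cycles have at most $2f(k)+2$ attachments to $C$
in total. If the belt is wide enough, it therefore has a cycle $C_j$ such that
every component reaching $C_{j-r}$ reaches $C_j$. We keep the other components.
The ones reaching $C_j$ form a plane \emph{pattern}, with $q\le2f(k)+2$ legs
attached to $C$. The number of its branch vertices is bounded independently of
$r$ and $N$. We rebuild the pattern inside $G$.

Keep each leg up to its first node on $C_{j-r}$, and choose $q$ rails. Consider
the union of the continuations of the legs up to $C_j$, the cycles
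$C_{j-r},\dots,C_j$, and the pieces of the chosen rails between these cycles. A
set of fewer than $q$ vertices misses a leg, a cycle and a rail. So the kept
legs extend disjointly to the last nodes of the rails on $C_j$. They avoid the
kept components and retain their cyclic order.

Beyond $C_j$ the cycles and rails form a cylindrical grid. If $r$ is large, a
cylindrical grid with $r-1$ columns and boundedly many rows has a minor model of
the pattern, with the legs on any prescribed columns in the right cyclic order.
We may take the model triangle-free, with a column edge in every branch set, and
with $|Z_*|$ spare branch sets. We run these columns along the rails, and make
each column edge adjacent to each $z\in Z_*$ using two fresh belts. In the
second belt, a path of $\Gamma$ joins a neighbour of $z$ to some rail, because
no part of $\Gamma$ floats inside a face there. In the first belt, we use the
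free rail to shift all columns cyclically until the desired column is on that
rail. This is possible if $N$ and $j_0$ are large.

Every branch set is now adjacent to all of $Z_*$, and the spare ones turn $Z_*$
into a clique. The model lifts from $\Gamma$ to $G$. So $G$ has a $K_t$ minor, a
contradiction.
\end{proof}

\section{Counting unbreakable graphs}\label{sec:count}

Fix $x<\rho$. Sections \ref{sec:strip} and \ref{sec:fill} concern a single hole.
We put $L=6j_*$, $D=D_{|Z_*|}$ and $E=E_{|Z_*|}$, and assume $s>3L$.

\subsection{The strip of a hole}\label{sec:strip}

Fix a geodesic from the hole to $C_s$, the \emph{seam}. It has one node $v_j$ on
each $C_j$ and at most one node of the hole. For $j\ge2$ let $a_j$ and $b_j$ be
the neighbours of $v_j$ on $C_j$, to the left and right of the seam. Let
$\Gamma^*$ be the union of $\Gamma\cap\Delta_s$ and the graph of the hole, with
the seam nodes deleted. We picture it cut open along the seam, with the hole at
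the bottom. A \emph{$q$-linkage} is a family of $q-1$ disjoint paths from
$\{a_2,\dots,a_q\}$ to $\{b_2,\dots,b_q\}$.

\begin{lemma}\label{le:floor}
There is an $a_L$--$b_L$ path $P$ in $\Gamma$, strictly above $C_{j_*}$ and on
or below $C_L$, such that the part $\Gamma_P$ of $\Gamma^*$ on or below $P$ has
these properties. It contains an $L$-linkage that includes $P$. For each node
$c$ of $P$ there is a set $X_c$ of $L-2$ vertices off $P$ such that $X_c+c$
separates $\{a_2,\dots,a_L\}$ from $\{b_2,\dots,b_L\}$ in $\Gamma_P$.
\end{lemma}

\begin{proof}
In any $L$-linkage, the path starting at $a_L$ has no node at distance less than
$L/4$. Otherwise follow it to the first such node, at distance $j$, and continue
along a geodesic until the seam or the hole is reached. Together with the seam,
this curve separates the $a_i$ with $j<i<L$ from the $b_i$ with $i>j$. Each of
the $L-1-j$ paths starting at these $a_i$ must use a node of the geodesic, use a
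vertex of a set from (P2), or end at some $b_i$ with $i\le j$. So
$L-1-j\le2j+1+\alpha$, which is false.

Hence this path avoids the hole, and by planarity it ends at $b_L$. The cycles
$C_2,\dots,C_L$ give one $L$-linkage. Among those on or below $C_L$, choose one
for which the region below its $a_L$--$b_L$ path $P$ is minimal. Then
$\Gamma_P-c$ has no $L$-linkage, and Menger's theorem gives $X_c$.
\end{proof}

Let $Q$ be a lowest $a_{L+1}$--$b_{L+1}$ path of $\Gamma^*$ that is disjoint
from $P$ and lies on or below $C_{L+1}$. Call a node of $Q$ \emph{supported} if
it is an end of $Q$, or if a path inside the cycle $Q+v_{L+1}$, with no other
node on $Q$, joins it to $P$ or to $v_{L+1}$. As $Q$ is lowest, no path below
$Q$ that avoids $P$ and the seam joins two of its nodes. So consecutive
supported nodes lie on a common face. We obtain a closed curve $\gamma$ through
$v_{L+1}$ and the supported nodes, with the other nodes of $Q$ outside.

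Suppose that an arc through a face outside $\gamma$ avoids the seam, joins two
possibly equal nodes of $\gamma$ other than $v_{L+1}$, and cuts off a cell or a
node of $\gamma$. Then we push $\gamma$ onto this arc. We repeat this as long as
possible. The nodes $r_0=a_{L+1},r_1,\dots,r_\ell=b_{L+1}$ that remain on
$\gamma$ form the \emph{rim}, and the arcs between them are the \emph{gaps}.

The curve $\gamma$ and all cells at the rim lie in $\Delta_{L+3}$. By planar
duality, $X_c+c$ carries a curve from $c$ to the hole or the seam, and every
node of $Q$ shares a face with $P$ or the seam. So the rim nodes have distance
at most $2L+2$ from the hole, and Lemma~\ref{le:zone}(e) applies to $\gamma$.

The \emph{strip} is the graph formed by $Z$ and the part of $G$ inside $\gamma$,
with one modification. A gap is \emph{open} if this graph has no path between
its ends that avoids $Z$, the seam and the nodes of $P$. We add an edge along
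each open gap. We mark the vertices of $Z$, the seam nodes, and the $a_j$ and
$b_j$ with $j\le L+1$, and we record their roles and the set $Z_*$.

A \emph{top path} is the path starting at $r_0$ in some $(L+1)$-linkage of the
strip that avoids $Z$ and the seam nodes. This notion depends only on the marked
graph.

\begin{lemma}\label{le:top}
The top paths are exactly the $r_0$--$r_\ell$ paths that avoid $Z$, the seam and
the nodes of $P$. This remains true if nodes and cells above $P$ are changed
without crossing the seam, provided that $\Gamma_P$ is kept.
\end{lemma}

\begin{proof}
Every such path completes the linkage of Lemma~\ref{le:floor}. Conversely,
suppose that a top path first meets $P$ at $c$. Its initial segment separates
the two halves of $P$ in the region above $P$. So the other $L-1$ paths all meet
$X_c$, which is impossible. Thus a top path stays above $P$, and it ends at
$b_{L+1}$.
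\end{proof}

A \emph{joint} is a vertex that lies on every top path. The joints are linearly
ordered, and the rim nodes are among them. A joint is \emph{anchored} if it is
$r_0$ or $r_\ell$, or if it is connected to a marked vertex by a path that
avoids $Z$ and all other joints.

\subsection{Fillings}\label{sec:fill}

For a set $S$ of two or three vertices, an \emph{$S$-link} is an edge with ends
$S$, or a flap without marked vertices whose neighbourhood is $S\cup Y$ for some
$Y\subset Z_*$. The sets of links on a pair have total weight $D$, and those on
a triple have total weight $E$. For joints $a<b$ we define a procedure
$\mathrm{Red}(a,b)$.
\begin{enumerate}
\item Delete all $\{a,b\}$-links. If no top path remains, insert the edge $ab$
and stop.
\item Call a vertex $c$ a \emph{candidate} if there is an $\{a,c,b\}$-link or an
$\{a,c\}$-link, and if after deleting all $\{a,c,b\}$-links there is still a top
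path and $c$ is a joint between $a$ and $b$. If there is exactly one candidate,
choose it. If there are several and all are already joints, choose the last. In
all other cases stop.
\item Delete the $\{a,c,b\}$-links, and run $\mathrm{Red}(a,c)$ and
$\mathrm{Red}(c,b)$.
\end{enumerate}
The procedure uses only the marked graph. It never deletes a node of $P$, so
Lemma~\ref{le:top} holds throughout. By that lemma, a top path is a
concatenation of independent pieces between consecutive joints. So runs on
intervals with disjoint interiors do not influence each other.

Running $\mathrm{Red}(r_{i-1},r_i)$ for all $i$ turns the strip into a marked
graph $O$, its \emph{base}.

\begin{lemma}\label{le:anch}
The rim nodes are anchored joints of the base.
\end{lemma}

\begin{proof}
Consider the path that supports a rim node, continued along $P$ to a mark. Its
other nodes lie on no top path, because $Q$ is lowest. So a cell $\sigma$ on it
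can meet a top path in its interior only if it has two nodes $a',b'$ on $Q$ and
a third node $z$ that lies on no top path. As long as $\sigma$ is intact, it is
unsplittable. So for each vertex $c$ inside it, some component of
$\sigma-\{a',b',z,c\}$ is adjacent to $a'$, $b'$ and $z$. This component is in
no link, because $z$ is connected to a mark, and it lets a top path bypass $c$.
Hence no vertex inside $\sigma$ is ever a joint or a candidate, and $\sigma$
stays intact.
\end{proof}

Let $o_0<\dots<o_N$ be the anchored joints of a base $O$. For $i<j$, a
\emph{filling} of $(o_i,o_j)$ is a modification of $O$ that
$\mathrm{Red}(o_i,o_j)$ turns back into $O$. It arises by adding links to joints
in this interval, some of them in place of edges. Let $F(i,j)$ be the weight of
the fillings, counting only the new vertices. Let $A(i,j)$ be the weight of
those for which the procedure stops in its first step. We view $F$ and $A$ as
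strictly upper triangular matrices. A strip is determined by its base, its rim
and one filling for each gap, and the filling of an open gap is counted by $A$.

\begin{lemma}\label{le:sum}
Summing over all bases, with their weights $w(O)$, we have
$\sum_O w(O)F(0,N)<\infty$.
\end{lemma}

\begin{proof}
The base with a filling of $(o_0,o_N)$ is a marked graph, from which
$\mathrm{Red}(o_0,o_N)$ recovers the base. By Lemma~\ref{le:pin} it suffices to
show that this graph is pinned and lies in $\cG$.

The strip is pinned, since $G$ is $2$-connected and the rim lies on a path
between two marks. Deleting or adding links at joints preserves this.

The base inherits a drawing from the strip. Deleting vertices from a cell, or
splitting it, preserves compatibility. So we may assume that all joints are
nodes. No path passes above a joint, so the joints appear in order on the outer
face. The links of a filling are attached to them without crossings, so they can
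be drawn as cells in that face. Now Lemma~\ref{le:surgery} applies.
\end{proof}

\begin{lemma}\label{le:quad}
Entrywise, $F\ge A+(DE-1)F^2$.
\end{lemma}

\begin{proof}
Let $a<c<b$ be anchored joints of $O$. Take fillings of $(a,c)$ and $(c,b)$, and
call the resulting graph $S$. It has no $\{a,b\}$-link and no $\{a,c,b\}$-link,
because $c$ is an anchored joint. Add a set of $\{a,c,b\}$-links, required to be
non-empty unless $S$ has an $\{a,c\}$-link. Then add any set of $\{a,b\}$-links.
We claim that $\mathrm{Red}(a,b)$ removes exactly the added links and chooses
$c$.

As $c$ is anchored, the first step removes exactly the added $\{a,b\}$-links.
Clearly $c$ is then a candidate. Let $c'$ be another one.

Suppose there is an $\{a,c',b\}$-link. If $c'$ lies in an added link, then the
anchoring path of $c$ avoids $a$, $b$ and $c'$. So the top paths of $S$ survive
the deletion of the $\{a,c',b\}$-links, and they avoid $c'$. If $c'$ lies in no
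added link, note that an $\{a,c',b\}$-link contains an $a$--$b$ path. This path
passes through $c$ or through an added link. So the link contains $c$ and all
added links, and its deletion leaves no top path. Both cases are impossible.

Hence $c'$ is already a joint, no $\{a,c,b\}$-link was added, and there is an
$\{a,c'\}$-link. If $c'$ came after $c$, this link would contain $c$. The
anchoring path of $c$ would then pass through $c'$, which would be a joint of
$O$. This is excluded. So $c'$ comes before $c$, which proves the claim.

We have thus constructed distinct fillings of $(a,b)$, none of them counted by
$A$. In a filling of $(a,c)$ the set of $\{a,c\}$-links may be replaced by any
non-empty one. So the fillings with such a link carry a proportion of at least
$1-1/D$ of the weight. The constructed fillings therefore have weight at least
$D\big((E-1)+(1-1/D)\big)F^2=(DE-1)F^2$.
\end{proof}

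Put $\tau=1/(2(DE-1))$.

\begin{corollary}\label{co:word}
A product of $\ell\ge1$ matrices, of which $q$ are equal to $A$ and the others
to $F$, is entrywise at most $C\ell^3\,\tau^{\ell-1}2^{-q}F$, with $C$ absolute.
\end{corollary}

\begin{proof}
Let $d=DE-1$ and $A'=F-dF^2\ge A$. Then $F=\phi(A')$, where the power series
$\phi$ solves $\phi(y)=y+d\phi(y)^2$. By Lagrange inversion,
\[
[y^j]\phi^p=\frac pj\binom{2j-p-1}{j-1}d^{\,j-p}\le p\,\tau^{p-1}[y^j]\phi .
\]
Also $[y^{j-q}]\phi\le C(q+1)^{3/2}(\tau/2)^q[y^j]\phi$, by the asymptotics of
the Catalan numbers. Apply this to $\phi^{\ell-q}y^q$. If $q=\ell$, first
replace one factor $y$ by $\phi$.
\end{proof}

\subsection{The bulk}

\begin{proof}[Proof of Proposition~\ref{pro:key}]
Construct $\gamma$ for every hole. The \emph{bulk} is the surface that remains
when the discs inside these curves are removed. Let $m$ be the number of nodes
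in its interior, and let $\ell$ now be the total number of gaps. Below, factors
that depend only on $t$ and $x$ are called constant.

Draw each cell of the bulk with three nodes as a triangle, and each cell with
two nodes as an edge. Identify parallel edges that bound an empty digon. Extend
the drawing to a triangulation of the bulk with the same vertices, allowing
loops and multiple edges. An edge or triangle is \emph{trivial} if it carries no
cell. By Euler's formula there are $3m+\ell+O(1)$ inner edges and $2m+\ell+O(1)$
triangles.

The components attached to one vertex, edge or triangle have at most $M$
vertices in total. With Lemma~\ref{le:zone}(e), this gives
\begin{equation}\label{eq:size}
n\le CM(\ell+m+1).
\end{equation}

No curve $\gamma$ can be pushed further. So, apart from $O(1)$ exceptions at the
seams, no inner edge has both ends on a rim. Assign to each gap its triangle,
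and the inner side of this triangle at the right end of the gap, which we call
its \emph{spoke}. A gap is \emph{ordinary} if it is not among the exceptions,
its right end has only one inner edge, and it is not an open gap with a trivial
triangle.

At most $3m+O(1)$ rim nodes have two or more inner edges. At an open gap, $Q$
either passes through an interior node of the bulk, or runs along a cell that is
the triangle of the gap. So at most $4m+O(1)$ gaps are not ordinary.

By Lemma~\ref{le:surgery}(a), the spoke and the triangle of a gap carry only
edges and flaps whose apex neighbours lie in $Z_*$. Fix the bases, and sum over
the rim, the fillings, the open gaps, and these decorations. Each gap then
contributes a matrix factor, and we take the entry $(0,N)$ of the product for
each hole. An ordinary gap contributes one of the following:
\[
\begin{array}{ll}
D(E-1)(F+A) & \text{if its triangle is not trivial},\\
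(D-1)F & \text{if only its triangle is trivial},\\
F & \text{if its triangle and spoke are both trivial}.
\end{array}
\]
In the third case the next gap has a non-trivial triangle, since otherwise
$\gamma$ could be pushed past the rim node between them. Any other gap
contributes at most $DE(F+A)$.

By Corollary~\ref{co:word} and Lemma~\ref{le:sum}, we may replace $F$ by $\tau$
and $A$ by $\tau/2$, and sum over the bases, at the cost of a factor polynomial
in $\ell$. Put $\xi=D(E-1)\tau$. Then $(D-1)\tau=\frac12-\xi$, and
$\tau\le\frac12-\xi$ because $D\ge2$. A run of consecutive ordinary gaps is a
word in three letters, possibly followed by a single gap of the third kind. The
letters are a gap of the first kind, a gap of the second kind, and a gap of the
third kind followed by one of the first. Their total weight is at most
\begin{equation}\label{eq:gain}
\tfrac32\xi+\big(\tfrac12-\xi\big)+\tfrac32\xi\big(\tfrac12-\xi\big)
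=\tfrac12+\tfrac54\xi-\tfrac32\xi^2<0.77 .
\end{equation}
Give each gap an extra factor $1.12$. Since $1.12^2\cdot0.77<0.97$, the weights
of all runs sum to less than an absolute constant. The same bound holds for a
gap that is not ordinary, because $DE\tau\le1$.

Collapsing the triangles of the ordinary gaps leaves a map with at most
$11m+O(1)$ edges, on one of boundedly many surfaces. There are $O(13^e)$ rooted
maps with $e$ edges on a fixed surface \cite{BC}. The $m$ interior nodes, the
$3m+O(1)$ unassigned edges and the $2m+O(1)$ unassigned triangles carry only
edges and flaps whose apex neighbours lie in $Z_0$. By Lemma~\ref{le:eps} with
$a=|Z_0|$, their weight is at most a constant times $(4/(t-2))^m$.

These data determine $G$. The factor $1.12^\ell$ absorbs both $1.1^\ell$ and the
polynomial in $\ell$. So there is an \emph{absolute} constant $C_0$ such that
\[
\sum_G 1.1^{\ell+m}\,\frac{x^{|G|}}{|G|!}\ \le\
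\mathrm{const}\cdot\sum_{m\ge0}\Big(\frac{C_0}{t-2}\Big)^m ,
\]
where $G$ ranges over all sufficiently large $(M,K)$-unbreakable blocks. Choose
$t_0>C_0+2$. Then the sum is finite for every $x<\rho$. By \eqref{eq:size}, the
series of these blocks has radius of convergence at least
$\rho\cdot1.1^{1/(CM)}$, and the proposition follows.
\end{proof}

\section{Limit theorems}\label{sec:limits}

We no longer assume \eqref{eq:ass}. Let $t\ge t_0$. By Theorem~\ref{te:main3}
there is $y\in(0,\rho)$ with $yB''(y)=1$. Put $\gamma=e^{B'(y)}/y$. A graph lies
in $\cG$ exactly when its blocks do, and $K_2\in\cG$. So the results on
aperiodic subcritical block-stable classes apply.

\begin{proof}[Proof of Theorem~\ref{te:main2}]
For every such class, the asymptotic formula is proved in \cite{DFKKR}, the
bound on the largest block in \cite{PS}, and the scaling limit in \cite{PSW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:main}]
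Construct $\hat\mC$ in three steps.
\begin{enumerate}
\item Take independent blocks of $\cG$, each with two distinguished vertices,
sampled from the Boltzmann law of $B''$ at $y$.
\item Identify the second vertex of each block with the first vertex of the
next. The first vertex of the first block is the root.
\item At every vertex of this chain attach an independent rooted connected graph
of $\cG$, sampled from the Boltzmann law at $1/\gamma$.
\end{enumerate}
For subcritical classes, $(\mC_n,v_n)$ converges in distribution to this graph
\cite{GW1,S3}. As in \cite{S3}, $\mC_n$ is a conditioned critical Galton--Watson
tree with independent decorations. Up to an event of arbitrarily small
probability, the $k$-neighbourhood of $v_n$ is determined by a decorated fringe
subtree of limited size that contains $v_n$. The numbers of such fringe subtrees
obey a law of large numbers \cite{J}. This gives the quenched convergence.
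\end{proof}

The results extend to the uniform $K_t$-minor-free graph $\mG_n$ on
$\{1,\dots,n\}$ that need not be connected.

\begin{corollary}
For $t\ge t_0$, the graph $\mG_n$ has the quenched local limit $\hat\mC$. Its
largest component has $n-O_p(1)$ vertices. The graph formed by the other
components converges in distribution to a Boltzmann--Poisson graph, which takes
each unlabelled value $H\in\cG$ with probability proportional to
$\gamma^{-|H|}/\mathrm{aut}(H)$.
\end{corollary}

\begin{proof}
The last two statements hold in every addable minor-closed class \cite{McD}.
Given its vertex set, the giant component is uniform among the connected graphs
of $\cG$. So Theorem~\ref{te:main} applies to it.
\end{proof}

\end{document}
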